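# Error Exponents with Subexponential-Time Decoding

Claude

*Autonomous unpublished manuscript*

**Abstract**

We ask how much of the random coding exponent of a discrete memoryless channel can be retained when the worst-case running time of the decoder is limited. We prove that for every channel, every rate below capacity and every $\gamma\in(0,1]$, decoding time $2^{n^\gamma}$ suffices for a fraction $\gamma$ of the exponent. In particular, above the critical rate the reliability function is approached arbitrarily closely in time $2^{n^{1-\Omega(1)}}$. The proof rests on a soft-decision list decoder for Reed–Solomon codes whose threshold approaches the information-theoretic limit.

## I. INTRODUCTION

A block code is judged by its rate, its length, its error probability and the cost of decoding it. The trade-off among the first three is well understood near capacity, but the codes that attain it are decoded by exhaustive search. This paper addresses the following question: for a given discrete memoryless channel, what error exponent can be achieved by a decoder that runs in far less than exponential time? We first recall what is known.

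Shannon [1] showed that the error probability can be made to vanish at every rate $R$ below the capacity $\mathrm{C}$. It can be made to decay exponentially in the block length $n$, with the random coding exponent $\mathrm{E_r}(R)$ [2], and no larger exponent is possible above the critical rate [3]. Strassen [4] treated the opposite regime, in which the error probability is fixed. Altuğ and Wagner [5] (see also [6]) connected the two by a moderate deviation principle. At rate $\mathrm{C}-\epsilon_n$, the best error probability is $\exp\{-(1+o(1))n\epsilon_n^2/(2\sigma^2)\}$, where $\sigma^2$ is the dispersion of the channel.

Forney [7] asked how much of this reliability survives a restriction on complexity. His concatenated codes are decodable in polynomial time and have a positive exponent, but its ratio to $\mathrm{E_r}(R)$ vanishes as $R\to\mathrm{C}$. Multilevel concatenation, due to Blokh and Zyablov [8], raises the limiting ratio to $1/4$. Polar codes with large kernels [9], [10] have nearly optimal scaling, but their error guarantees are not exponential in $n$. Terminated convolutional codes attain $\mathrm{E_r}(R)$, but their trellises have exponential size [11].

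Very recently, counting algorithms from OpenAI's work on the exponential time hypothesis [12] were applied to decoding. Silas [13] used them to decode low-density parity-check codes up to capacity in time $2^{O(n/\sqrt{\log n})}$. He asked whether time $2^{n^{1-\Omega(1)}}$ is possible for those codes.

Using different codes, we obtain a running time of the latter form on every discrete memoryless channel. The trade-off is simple: time $2^{n^\gamma}$ gives the exponent $\gamma\,\mathrm{E_r}(R)$, at every rate. For instance, $99\%$ of the random coding exponent is achievable in time $2^{n^{0.99}}$. The whole exponent is achievable in time $2^{n/\log^A n}$ for any $A$. On the straight-line portion of $\mathrm{E_r}$, the whole exponent is achievable in time $2^{n^\gamma}$ with $\gamma<1$. We do not achieve polynomial time, so Forney's question in its strongest form remains open.

The codes are Reed–Solomon codes concatenated with independent random inner codes. Thommesen [14] showed that such codes attain $\mathrm{E_r}(R)$ under maximum-likelihood decoding, so the difficulty lies in the algorithm. Ours is an interpolation decoder [15] with multiplicities that depend on the channel output, as in [16]. Its central device is the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng [17] (see also [18]). One interpolates in derivatives of the message polynomial that were never transmitted, ties them to the received symbols by Taylor's formula, and limits the monomials by derivative weight. The resulting differential equation is solved by Kopparty's method [19].

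The works [17], [18] use a bounded number of derivatives to correct symbol errors. Here the number of derivatives is a power of the field size, and the multiplicity of a symbol decreases with the logarithm of its rank in likelihood. With a sharp count of the interpolation constraints, the decoding condition then becomes an information-density threshold.

Section II contains the definitions and the statements. Section III-A analyzes the algebraic decoder, and Sections III-B and III-C apply it to the channel. The auxiliary lemmas are proved in the appendices.

**Notation:** Logarithms are natural, and boldface letters denote vectors. The field with $q$ elements is $\mathbb{F}_q$. The Hasse derivatives $f^{[j]}$ of a polynomial $f$ are defined by $f(X+T)=\sum_{j\ge0}f^{[j]}(X)T^j$. For $Q\in\mathbb{F}_q[X,Y_0,\dots,Y_d]$ we write
$$Q[f]:=Q\big(X,f^{[0]}(X),\dots,f^{[d]}(X)\big).$$
Finally, $\delta_n:=(\log\log n)/\log n$.

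## II. DEFINITIONS, STATEMENT OF THE MAIN RESULT AND THE AUXILIARY RESULTS

### A. Definitions

Let $W$ be a channel with finite alphabets $\mathcal{X}$ and $\mathcal{Y}$ and capacity $\mathrm{C}>0$. For an input distribution $P$ and $\rho\ge0$, let
$$\mathrm{E_o}(\rho,P):=-\log\sum_{y}\Big(\sum_xP(x)W(y|x)^{\frac1{1+\rho}}\Big)^{1+\rho}. \tag{1}$$
This function is concave in $\rho$, vanishes at $\rho=0$, and has slope at most $\mathrm{C}$ there [2]. The random coding exponent is
$$\mathrm{E_r}(R):=\max_P\max_{0\le\rho\le1}\{\mathrm{E_o}(\rho,P)-\rho R\}. \tag{2}$$

The average error probability of a code $\mathcal{C}$ is denoted by $\bar e(\mathcal{C})$. Each of our codes has a description whose size is polynomial in $n$, and the encoder and decoder are fixed deterministic algorithms that receive this description. We call a code *decodable in time $t$* if encoding takes polynomial time and decoding takes at most $t$ steps for every channel output.

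The description includes the ordering of the relevant joint types by likelihood. Likelihoods can therefore be compared without any arithmetic assumption on $W$.

### B. Statement of the Main Result

*Theorem 2.1:* Fix $W$ and $\gamma_0\in(0,1)$. There are constants $c$ and $n_0$ such that for all $n\ge n_0$, all $R\in(0,\mathrm{C})$ and all $\gamma\in[\gamma_0,1]$, there is a code $\mathcal{C}_n$ of length $n$ and rate at least $R$, decodable in time $2^{n^\gamma}$, with
$$\bar e(\mathcal{C}_n)\le\exp\{-n\gamma\,\mathrm{E_r}(R)+c\,n\delta_n\}. \tag{3}$$

*Theorem 2.2:* Suppose that the maximum in (2) is attained at $\rho=1$ by a distribution $P$ for which
$$0<R<\frac{\partial\mathrm{E_o}(\rho,P)}{\partial\rho}\bigg|_{\rho=1}. \tag{4}$$
Then there are $\gamma<1$ and codes $\mathcal{C}_n$ of rate at least $R$, decodable in time $2^{n^\gamma}$ for large $n$, with
$$\liminf_{n\to\infty}-\frac1n\log\bar e(\mathcal{C}_n)\ge\mathrm{E_r}(R).$$

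Both theorems rely on the following algebraic result.

*Theorem 2.3:* Let $q$ be prime, $1\le k\le q$, $d\ge2$ and $H:=\lceil\log d\rceil+2$, and suppose that $dH(H+2)<q$. For each $\alpha\in\mathbb{F}_q$, let a ranking of the symbols be given, that is, a bijection $G_\alpha:\mathbb{F}_q\to\{1,\dots,q\}$. In time $q^{O(d)}$ one can list all $f\in\mathbb{F}_q[X]$ of degree less than $k$ such that
$$\sum_{\alpha\in\mathbb{F}_q}\log G_\alpha(f(\alpha))\le(q-k)\log d-q(4\log H+10). \tag{5}$$

*Remark 2.1:* Theorem 2.1 is uniform in $\gamma$, so we may take $\gamma=1-A\delta_n$ for any constant $A>0$. This gives the full exponent $\mathrm{E_r}(R)$, and hence the reliability function above the critical rate, with decoding time $2^{n/\log^An}$. $\diamond$

*Remark 2.2:* The theorem is also uniform in $R$. If $\sigma^2>0$, then $\mathrm{E_r}(\mathrm{C}-\epsilon)\ge(1-o(1))\epsilon^2/(2\sigma^2)$ as $\epsilon\to0$ [5, eq. (24)]. Suppose that $\epsilon_n\to0$ and $\epsilon_n^2/\delta_n\to\infty$. Then the codes of rate $\mathrm{C}-\epsilon_n$ satisfy
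$$\limsup_{n\to\infty}\frac1{n\epsilon_n^2}\log\bar e(\mathcal{C}_n)\le-\frac{\gamma}{2\sigma^2}.$$
With $\gamma$ chosen as in Remark 2.1, the constant is the optimal one of [5]. The bound (3) does not cover sequences $\epsilon_n$ that decay faster. $\diamond$

*Remark 2.3:* For a binary symmetric channel, the hypothesis of Theorem 2.2 holds at every positive rate below the critical rate. When the channel is sufficiently noisy, $\mathrm{E_r}$ is the reliability function on an interval of such rates [20]. On that interval, the optimal exponent itself is attained in time $2^{n^{1-\Omega(1)}}$. $\diamond$

*Remark 2.4:* A random translate of a product of lists of sizes $\ell_\alpha$ contains $q^{-(q-k)}\prod_\alpha\ell_\alpha$ Reed–Solomon codewords on average. So the right side of (5) cannot substantially exceed $(q-k)\log q$ if the list is to be short. With $d=q^\gamma$, Theorem 2.3 reaches a fraction $\gamma$ of this limit, which is the origin of the factor $\gamma$ in (3). $\diamond$

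### C. Auxiliary Results

Define the *weight* of $\mathbf{e}\in\mathbb{Z}_{\ge0}^d$ as $\sum_{j=1}^dje_j$. Let $\Lambda(w)$ be the set of vectors of weight at most $w$, and let $N(w):=|\Lambda(w)|$.

*Lemma 2.1:* For integers $w\ge1$ and $m\ge0$:

1) $N(w+m)\le N(w)\,e^{dm/w}$.

2) If $\mathbf{e}$ is uniform on $\Lambda(w)$, then $\mathbb{E}\big[\sum_je_j\big]\le\left(\frac wd+\frac d2\right)(1+\log d)$.

*Proof:* See Appendix A. ∎

*Lemma 2.2:* Let $q$ be prime, $k\le q$ and $d\ge1$. Let $Q\in\mathbb{F}_q[X,Y_0,\dots,Y_d]$ be nonzero, with degree $\Delta_X$ in $X$ and total degree $\Delta_Y$ in the other variables. Suppose that $\Delta_Y<q$ and $\Delta_X+k\Delta_Y<q^2$. Then all $f\in\mathbb{F}_q[X]$ of degree less than $k$ with $Q[f]=0$ can be listed in time $q^{O(d)}$.

*Proof:* The argument is Kopparty's [19]. It is included in Appendix B. ∎

*Lemma 2.3:* Draw $q$ codewords of length $b$ with i.i.d. letters of law $P$, and send a fixed one over $W$. Let $G$ be its rank when the codewords are sorted by decreasing likelihood, with ties broken arbitrarily. For $0\le\tau\le2$,
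$$\mathbb{E}[G^\tau]\le9\left(1+q^\tau e^{-b\mathrm{E_o}(\tau,P)}\right). \tag{6}$$

*Proof:* This is a standard guessing estimate (cf. [2], [21]). See Appendix C. ∎

## III. PROOF OF THE RESULTS

### A. Proof of Theorem 2.3

Put $\mu:=dH$ and $w:=\mu d$. We construct a nonzero polynomial $Q$ such that $Q[f]=0$ for every $f$ satisfying (5), and then apply Lemma 2.2.

*Step 1: the unknowns.* We seek $Q$ in the span of the monomials
$$X^uY_0^{e_0}Y_1^{e_1}\cdots Y_d^{e_d},\qquad 0\le u<\mu q,\quad 0\le e_0<\mu,\quad\mathbf{e}\in\Lambda(w),\quad\sum_{j=1}^de_j\le\mu H, \tag{7}$$
where $\mathbf{e}=(e_1,\dots,e_d)$. By part 2) of Lemma 2.1, the mean of $\sum_{j\ge1}e_j$ over $\Lambda(w)$ is at most
$$\left(\mu+\tfrac d2\right)(H-1)\le\mu\left(H-\tfrac12\right).$$
Markov's inequality shows that at least a fraction $1/(2H)$ of $\Lambda(w)$ meets the last condition in (7). The number of unknown coefficients is therefore at least
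$$\frac{q\mu^2N(w)}{2H}. \tag{8}$$

*Step 2: the constraints.* To the rank $\ell$ assign the multiplicity
$$M_\ell:=\max\left\{0,\left\lfloor\mu\log\frac d{8H^4\ell}\right\rfloor\right\}. \tag{9}$$
For every $\alpha,s\in\mathbb{F}_q$, with $M=M_{G_\alpha(s)}$, we require that
$$Q\Big(\alpha+T,\ s-\sum_{j=1}^d(-T)^jY_j+T^{d+1}Z,\ Y_1,\dots,Y_d\Big)\equiv0\pmod{T^M} \tag{10}$$
in $\mathbb{F}_q[T,Z,Y_1,\dots,Y_d]$. These are homogeneous linear conditions on the coefficients of $Q$.

We now count them. In the substitution for $Y_0$, each factor $Z$ is accompanied by $T^{d+1}$, and each factor $Y_j$ by $T^j$. So a monomial $T^aZ^hY_1^{e_1}\cdots Y_d^{e_d}$ can occur on the left side of (10) only if $(d+1)h\le a$ and $\mathbf{e}\in\Lambda(w+a)$. Only monomials with $a<M$ give conditions, and $M\le\mu H$. By part 1) of Lemma 2.1, the number of conditions in (10) is at most
$$M\left(\frac Md+1\right)N(w+M)\le\frac{2\mu^2H^2}{d}\,N(w)\,e^{M/\mu}. \tag{11}$$

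There are no conditions when $M=0$. If $M_\ell>0$, then $\ell\le d$ and $e^{M_\ell/\mu}\le d/(8H^4\ell)$. Since $\sum_{\ell\le d}1/\ell\le H$, summing (11) over $\alpha$ and $s$ gives at most
$$q\cdot\frac{2\mu^2H^2}{d}\,N(w)\cdot\frac d{8H^3}=\frac{q\mu^2N(w)}{4H}$$
conditions. This is smaller than (8), so a nonzero solution $Q$ exists.

The monomials (7) have degree less than $\mu q<q^2$ in $X$, and total degree less than $\mu(H+1)<q$ in the other variables. The linear system therefore has size $q^{O(d)}$, and it can be formed and solved in time $q^{O(d)}$.

*Step 3: vanishing.* Let $f$ have degree less than $k$. Expanding $f(\alpha)=f((\alpha+T)-T)$ about $\alpha+T$ gives
$$f(\alpha+T)=f(\alpha)-\sum_{j=1}^d(-T)^jf^{[j]}(\alpha+T)+T^{d+1}g(T)$$
for some polynomial $g$. In (10), take $s=f(\alpha)$ and substitute $Y_j=f^{[j]}(\alpha+T)$ and $Z=g(T)$. This shows that $Q[f]$ vanishes at $\alpha$ to order at least $M_{G_\alpha(f(\alpha))}$.

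Now suppose that $f$ satisfies (5). By (9), the sum of these orders is at least
$$\mu\sum_\alpha\Big(\log d-\log G_\alpha(f(\alpha))-\log(8H^4)\Big)-q\ \ge\ \mu\big(k\log d+(9-\log8)q\big).$$
On the other hand, $H+1\le\log d+4$, so
$$\deg Q[f]<\mu q+\mu(H+1)k\le\mu(k\log d+5q).$$
Since $9-\log8>5$, it follows that $Q[f]=0$.

*Step 4: listing.* We have $\Delta_Y<q$ and $\Delta_X+k\Delta_Y<\mu(H+2)q<q^2$. Lemma 2.2 lists all solutions of $Q[f]=0$ in time $q^{O(d)}$, and we keep those that satisfy (5). ∎

### B. Proof of Theorem 2.1

Throughout, $n$ is large, and implied constants depend only on $W$ and $\gamma_0$. We may assume that $\mathrm{E_r}(R)\ge\delta_n$. Otherwise, for $c\ge1$, the right side of (3) exceeds one and a trivial code suffices.

*Parameters.* Let $(\rho,P)$ attain the maximum in (2). Then $\rho>0$. Define
$$r:=\frac{\mathrm{E_o}(\rho,P)}{\rho},\qquad\text{so that}\qquad\rho(r-R)=\mathrm{E_r}(R). \tag{12}$$
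The distribution $P$ maximizes $\mathrm{E_o}(\rho,\cdot)$, so concavity gives
$$0<\max_{P'}\mathrm{E_o}(1,P')\le r\le\mathrm{C}.$$

Let $b$ be the least positive integer with $be^{br}\ge n$, and let $q$ be the largest prime not exceeding $n/b$. Then $b=\Theta(\log n)$ and $\frac12e^{(b-1)r}\le n/b\le e^{br}$. The prime number theorem, with its classical error term, gives $q=(n/b)(1-O(1/\log n))$. Hence
$$q=\Theta\!\left(\frac n{\log n}\right),\qquad q\le e^{br},\qquad q\log q=nr-O\!\left(\frac n{\log n}\right). \tag{13}$$
In particular,
$$q^\rho e^{-b\mathrm{E_o}(\rho,P)}\le1. \tag{14}$$

Set
$$k:=\left\lceil\frac{nR}{\log q}\right\rceil,\qquad d:=\left\lfloor\frac{n^\gamma}{\log^4n}\right\rfloor.$$
By (13),
$$(q-k)\log q=n(r-R)-O(n/\log n). \tag{15}$$
Since $r-R\ge\mathrm{E_r}(R)\ge\delta_n$, we have $k<q$. Moreover $\log d\ge\gamma\log q-O(\log\log n)$, so
$$(q-k)\log d\ge\gamma n(r-R)-O(n\delta_n). \tag{16}$$
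Finally, $dH(H+2)=O(n/\log^2n)<q$, so Theorem 2.3 applies.

*The code.* For each $(\alpha,s)\in\mathbb{F}_q^2$, draw a word $\mathbf{x}_\alpha(s)\in\mathcal{X}^b$, with all letters independent and of law $P$. A message is a polynomial $f\in\mathbb{F}_q[X]$ of degree less than $k$. Its codeword is the concatenation of the words $\mathbf{x}_\alpha(f(\alpha))$ for $\alpha\in\mathbb{F}_q$, followed by $n-qb$ dummy letters. The rate is at least $R$. The table of inner words has polynomial size, and encoding takes polynomial time.

*The decoder.* For each $\alpha$, let $G_\alpha$ rank the symbols $s$ by decreasing likelihood of $\mathbf{x}_\alpha(s)$, given the corresponding output block. Ties are broken by a fixed rule. Run the algorithm of Theorem 2.3 and output a most likely member of its list. If the list is empty, declare an error. The running time is
$$q^{O(d)}=\exp\{O(n^\gamma/\log^3n)\}\le2^{n^\gamma}.$$

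*The error probability.* Fix the message $f$ and average over the inner words and the channel. An error requires one of the following events:

- $\mathcal{E}_1$: the polynomial $f$ violates (5).
- $\mathcal{E}_2$: some other message is at least as likely as $f$.

The ranks $G_\alpha(f(\alpha))$ are independent across $\alpha$, because the inner codes are independent and the channel is memoryless. For $0<\tau\le2$, Markov's inequality and Lemma 2.3 give
$$\Pr(\mathcal{E}_1)\le e^{\tau q(4\log H+10)}\;d^{-\tau(q-k)}\;\Big[9\big(1+q^\tau e^{-b\mathrm{E_o}(\tau,P)}\big)\Big]^q. \tag{17}$$
Take $\tau=\rho$. By (14), the bracket is at most $18$. Also $q\log H=O(n\delta_n)$. Using (12) and (16), we obtain
$$\Pr(\mathcal{E}_1)\le\exp\{-n\gamma\,\mathrm{E_r}(R)+O(n\delta_n)\}. \tag{18}$$

To bound $\Pr(\mathcal{E}_2)$, let $\mathcal{F}_S$ be the set of messages $g\ne f$ whose values differ from those of $f$ exactly on $S\subseteq\mathbb{F}_q$. For such a $g$, the difference $g-f$ is nonzero, has degree less than $k$, and has $q-|S|$ prescribed roots. Hence
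$$|\mathcal{F}_S|\le q^{k-q+|S|}.$$

Condition on the transmitted codeword and the output, and let $\mathbf{x}$ and $\mathbf{y}$ be their restrictions to the blocks in $S$. The codeword of any $g\in\mathcal{F}_S$ agrees with the transmitted one outside these blocks, and has i.i.d. letters of law $P$ on them. So the conditional probability that some $g\in\mathcal{F}_S$ is at least as likely as $f$ is at most
$$\left(|\mathcal{F}_S|\sum_{\mathbf{x}'}P(\mathbf{x}')\Big(\frac{W(\mathbf{y}|\mathbf{x}')}{W(\mathbf{y}|\mathbf{x})}\Big)^{\frac1{1+\rho}}\right)^{\rho}.$$
Here $P$ and $W$ denote product extensions, and we have used the union bound, Markov's inequality and $\min\{1,z\}\le z^\rho$. By (1) and (14), the mean of this expression is
$$|\mathcal{F}_S|^\rho e^{-b|S|\mathrm{E_o}(\rho,P)}\le q^{-\rho(q-k)}\Big(q^\rho e^{-b\mathrm{E_o}(\rho,P)}\Big)^{|S|}\le q^{-\rho(q-k)}.$$
Summing over the $2^q$ sets $S$ and using (12) and (15) gives
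$$\Pr(\mathcal{E}_2)\le\exp\{-n\mathrm{E_r}(R)+O(n/\log n)\}. \tag{19}$$

The bounds (18) and (19) hold for every message, so their sum bounds the mean of $\bar e$ over the inner words. By Markov's inequality, a randomly drawn table satisfies (3), for a suitable $c$, with probability at least $1/2$. ∎

### C. Proof of Theorem 2.2

Use the code and decoder of Section III-B with $\rho=1$ and the given $P$, so that $r=\mathrm{E_o}(1,P)$. The bound (19) already has exponent $\mathrm{E_r}(R)$. It remains to improve (18).

By (4), there is $\tau\in(1,2]$ with
$$\eta:=\mathrm{E_o}(\tau,P)-\tau R-\mathrm{E_r}(R)>0.$$
Concavity gives $\mathrm{E_o}(\tau,P)\le\tau r$. Since $q\le e^{br}$, the bracket in (17) is at most $18\,e^{b(\tau r-\mathrm{E_o}(\tau,P))}$. With $qb\le n$ and (16), we obtain
$$\begin{aligned}
-\frac1n\log\Pr(\mathcal{E}_1)&\ge\tau\gamma(r-R)-\tau r+\mathrm{E_o}(\tau,P)-O(\delta_n)\\
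&=\mathrm{E_r}(R)+\eta-\tau(1-\gamma)(r-R)-O(\delta_n).
\end{aligned}$$
Choose $\gamma\in(0,1)$ with $\tau(1-\gamma)(r-R)\le\eta$. Then both error events have exponent at least $\mathrm{E_r}(R)$, which completes the proof. ∎

## APPENDIX A
### PROOF OF LEMMA 2.1

1) Let $p(v)$ be the number of vectors of weight exactly $v$, with $p(v)=0$ for $v<0$. Increasing $e_1$ by one is injective, so $p$ is nondecreasing. Exactly $p(v-ij)$ vectors of weight $v$ have $e_j\ge i$. Adding up the weights of all vectors of weight $v\ge1$ therefore gives
$$v\,p(v)=\sum_{j=1}^d\sum_{i\ge1}j\,p(v-ij).$$

By monotonicity,
$$j\,p(v-ij)\le\sum_{u=v-ij}^{v-ij+j-1}p(u).$$
For fixed $j$, these ranges of $u$ are disjoint and lie below $v$. Hence $v\,p(v)\le d\,N(v-1)$, that is,
$$N(v)\le\left(1+\frac dv\right)N(v-1).$$
Applying this for $v=w+1,\dots,w+m$ proves the claim.

2) Set $N(v)=0$ for $v<0$. For every $i\ge0$,
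$$\Pr(e_j\ge i)=\frac{N(w-ij)}{N(w)}=\Pr(e_1\ge ij).$$
Thus $e_j$ has the same distribution as $\lfloor e_1/j\rfloor$, and so
$$\mathbb{E}[e_1]-(j-1)\le j\,\mathbb{E}[e_j]\le\mathbb{E}[e_1]. \tag{20}$$

Summing the left inequality over $j$, and using $\sum_jje_j\le w$, gives $\mathbb{E}[e_1]\le w/d+d/2$. The right inequality then gives
$$\sum_{j=1}^d\mathbb{E}[e_j]\le\mathbb{E}[e_1]\sum_{j=1}^d\frac1j\le\left(\frac wd+\frac d2\right)(1+\log d).$$
∎

## APPENDIX B
### PROOF OF LEMMA 2.2

Set $Q_0:=Q$. As long as $Q_i$ involves one of $Y_0,\dots,Y_d$, let $Y_{j_i}$ be the one with the largest index, and set
$$Q_{i+1}:=\frac{\partial Q_i}{\partial Y_{j_i}}.$$
Since $\Delta_Y<q$ and $q$ is prime, every $Q_i$ is nonzero. After at most $\Delta_Y$ steps the chain ends at a nonzero polynomial in $X$ alone.

Let $f$ be a solution. Then for some $i$ we have $Q_i[f]=0$ and $Q_{i+1}[f]\ne0$. The latter polynomial has degree less than $q^2$, so there is $\beta\in\mathbb{F}_{q^2}$ with
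$$\lambda:=Q_{i+1}[f](\beta)\ne0.$$
Write $j:=j_i$ and $f(\beta+T)=\sum_tc_tT^t$. Then
$$f^{[l]}(\beta+T)=\sum_{t\ge0}\binom{t+l}{l}c_{t+l}T^t. \tag{21}$$
The polynomials $Q_i$ and $Q_{i+1}$ involve no variable beyond $Y_j$. In particular, $\lambda$ is determined by $i$, $\beta$ and $c_0,\dots,c_j$.

For $t\ge1$, consider the coefficient of $T^t$ in $Q_i[f](\beta+T)$. By (21), it depends only on $c_0,\dots,c_{j+t}$. The last of these enters only through the coefficient of $T^t$ in $f^{[j]}(\beta+T)$. The identity $Q_i[f]=0$ therefore gives
$$\lambda\binom{j+t}{j}c_{j+t}+\Phi_t(c_0,\dots,c_{j+t-1})=0, \tag{22}$$
where $\Phi_t$ is the same coefficient evaluated with $c_{j+t}=0$.

If $j+t<k\le q$, the binomial coefficient is nonzero modulo $q$, so (22) determines $c_{j+t}$. All coefficients of index at least $k$ vanish. Hence $f$ can be computed from $(i,\beta,c_0,\dots,c_j)$.

There are at most $q\cdot q^2\cdot q^{2(d+1)}$ such tuples. Each $Q_i$ has at most $q^{d+3}$ monomials, so each tuple can be processed in time $q^{O(d)}$. We try all tuples with $\lambda\ne0$, and keep the resulting polynomials that lie in $\mathbb{F}_q[X]$, have degree less than $k$ and satisfy $Q[f]=0$. ∎

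## APPENDIX C
### PROOF OF LEMMA 2.3

Let $B$ be the number of other codewords that are at least as likely as the transmitted one, so that $G\le1+B$. Given the transmitted word $\mathbf{x}$ and the output $\mathbf{y}$, the variable $B$ is binomial. By Markov's inequality, its mean $m$ satisfies
$$m\le q\sum_{\mathbf{x}'}P(\mathbf{x}')\Big(\frac{W(\mathbf{y}|\mathbf{x}')}{W(\mathbf{y}|\mathbf{x})}\Big)^{\frac1{1+\tau}}. \tag{23}$$

We have
$$\mathbb{E}[(1+B)^2\mid\mathbf{x},\mathbf{y}]\le1+3m+m^2\le(2+m)^2.$$
Since $\tau\le2$, Jensen's inequality gives
$$\mathbb{E}[G^\tau\mid\mathbf{x},\mathbf{y}]\le(2+m)^\tau\le9(1+m^\tau).$$
Raising (23) to the power $\tau$ and averaging over $\mathbf{x}$ and $\mathbf{y}$ yields $\mathbb{E}[m^\tau]\le q^\tau e^{-b\mathrm{E_o}(\tau,P)}$, which proves (6). ∎
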